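# Lower Bounds on the Size of Monotone Circuits with Span Program and Mixed-Integer Gates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monotone circuits and monotone span programs over different fields can each be exponentially smaller than the others, and the known lower bounds treat these models separately. We prove a lower bound for their combination. For an explicit family of $N$-node graphs, deciding whether a set of nodes contains a maximum stable set requires size $2^{\Omega(N)}$ in monotone circuits whose gates are span programs over arbitrary fields, slice functions, and mixed-integer programs with few integer variables. This is optimal up to the constant in the exponent, and it gives an exponential lower bound for quasi-linear secret sharing.

The proof reduces a circuit of arbitrary depth to one of its gates. It builds on a structure theorem for index gadgets of constant size, and uses the graphs of Schade, Sinha & Weltge and, for mixed-integer gates, their error-tolerant approach.

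## 1 Introduction

A monotone function can be easy for one kind of computation and hard for another. Fix a list of $N$ linear equations over $\mathbb F_2$ and ask whether a given sublist is unsatisfiable. This happens exactly if $0=1$ is a linear combination of the chosen equations, so the function has a monotone span program [12] of linear size. For suitable lists, monotone circuits need size $2^{N^{\Omega(1)}}$ [11].

In the other direction, some functions have small monotone circuits but need exponential span programs over every field, and some have small span programs in one characteristic only [18]. As a further example, bipartite matching has a small linear program but no small monotone circuit [6].

These examples suggest using the models together, as gates of one circuit. Such combinations arise in secret sharing. Span programs describe linear schemes, and composing linear schemes over different fields along a formula gives the *quasi-linear* schemes of Beimel & Ishai [4]. Recent schemes for general access structures instead follow formulas over slice functions [2]. To our knowledge, no superpolynomial lower bound for an explicit function was known against formulas that mix fields, or against circuits with span program gates over even one field. In this work, we prove such a bound.

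Let us specify the model. A gate has a finite set $\mathcal V$ of wires, each attached to an input or an earlier gate. Several wires may be attached to the same node. Let $T\subseteq\mathcal V$ be the set of wires carrying $1$.

- A *span program gate* has its own field, a vector for each wire, and a target vector. It accepts if the vectors of $T$ span the target. Its size is $|\mathcal V|$.
- A *slice gate* has a threshold $\theta$. It rejects if $|T|<\theta$, accepts if $|T|>\theta$, and is arbitrary if $|T|=\theta$. Its size is $|\mathcal V|$.
- A *MIP gate* has a nonempty family $\mathcal F\subseteq 2^{\mathcal V}$ and an integer $\theta$. It accepts if $\max_{F\in\mathcal F}|F\cap T|\ge\theta$. It comes with a mixed-integer linear set, given by $\mu$ inequalities, any number of equations and $\kappa$ integer variables, whose convex hull projects affinely onto $\operatorname{conv}\{\chi(F):F\in\mathcal F\}$. Its size is $(\mu+|\mathcal V|)(2+\kappa|\mathcal V|)^{\kappa}$.

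The size of a circuit is its number of nodes plus the sizes of its gates. For a graph $H$ and $S\subseteq V(H)$, let $\mathrm{STAB}_H(S)=1$ if $S$ contains a maximum stable set of $H$, and $0$ otherwise.

**Theorem 1.1.** *There are a constant $c>0$ and an explicit infinite family of bounded-degree graphs such that, for each $N$-node graph $H$ in the family, every circuit with span program, slice and MIP gates that computes $\mathrm{STAB}_H$ has size at least $2^{cN}$.*

Every monotone function of $N$ variables has a circuit of size $O(N2^N)$, so only the constant can be improved. We note two consequences.

- A formula with $t$ leaves over span program and slice gates has size $O(t)$ once gates with a single wire are contracted. A secret-sharing scheme that follows the formula hands out at least one share per leaf. Hence quasi-linear schemes for $\mathrm{STAB}_H$ need total share size $2^{\Omega(N)}$, even when combined with schemes for slices.
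- If a circuit for $\mathrm{STAB}_H$ has polynomially many gates, wires and inequalities, then one of its MIP gates has $\Omega(N/\log N)$ integer variables.

The reduction to a single gate rests on the following statement. For $x\in(\Sigma^m)^n$ and $y\in[m]^n$, write $x_y=(x_{1,y_1},\dots,x_{n,y_n})$. All densities refer to uniform measures.

**Theorem 1.2.** *For every finite alphabet $\Sigma$ with $|\Sigma|\ge2$, every $\gamma\in(0,1)$ and every $C\ge1$, there is an $m$ such that for all large $n$ there is an $\alpha\in(0,C^{-n}]$ with the following property.*

*For each $A\subseteq(\Sigma^m)^n$ there is a set $R\subseteq A$ of density at most $C^{-n}$ such that, for all but a $C^{-n}$ fraction of $y\in[m]^n$, there is a set $Z$ of density at most $C^{-n}\alpha$ for which the following holds. Every $x\in A\setminus(R\cup Z)$ has a set $I\subseteq[n]$ with $|I|\le\gamma n$ such that $\{x'\in A:x'_y=z\}$ has density at least $\alpha$ for every $z\in\Sigma^n$ that agrees with $x_y$ on $I$.*

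The two exceptional sets play different roles. The set $R$ does not depend on $y$, so it can be deleted before $y$ is chosen. The set $Z$ depends on $y$, but it is too small to cover any set of density $\alpha$.

Related to ours is the work of Schade, Sinha & Weltge [21], which extends Göös, Jain & Watson [10]. They compose constraints on an expander with a gadget of constant size, and prove a nonnegative rank bound that tolerates a small error. By a theorem of Cevallos, Weltge & Zenklusen [8], this tolerance carries the bound over to a single mixed-integer formulation.

We use their graph construction and their route to integer variables. Both proofs involve a local *window* in each gadget, although our windows are different objects. Their parity constraints are refuted by one span program over $\mathbb F_2$, so we need other constraints. Where they use a mutual information argument, we use a second-moment estimate.

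For a single span program over any field, the bound $2^{\Omega(N)}$ is due to Pitassi & Robere [18]. Section 6.1 adapts their use of Razborov's rank method [20]. A nearly exponential bound for formulas over slices appears in [2]. For AND and OR gates, which are a special case of our model, the largest published bound we know is $2^{N^{1/2-o(1)}}$ [7]. Deleting exceptional inputs gate by gate is taken from Garg, Göös, Kamath & Sokolov [9]. Their gadgets have polynomial size, and a natural analogue of their key lemma fails for small gadgets [3].

Approximating rectangles by nonnegative combinations of subcubes is the approach of [14]. Processing one block at a time under a weighted moment bound resembles the product averaging in [17]. The functional in Lemma 4.2 follows [1, 5].

Our constants are very large. The theorem does not cover general secret-sharing schemes, the polynomial programs of [19], or the linear programming gates of [16], whose optimal values need not be separated by a gap.

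**Structure.** Section 2 describes the graphs and the inputs we use. Section 3 derives Theorem 1.1 from Theorem 1.2 and a statement about one gate. Section 4 provides two tools, and Sections 5 and 6 prove these two statements. Elementary claims are proved in the appendix.

## 2 Instances

### 2.1 Graph family

Let $G=(V,E)$ be a $k$-regular graph with $n$ edges, and let $\delta(v)$ be the set of edges at $v$. The colors are the elements of $[m]\times[\ell]$, where $m$ and $\ell$ are constants chosen later.

As in [21], the nodes of $H$ are the pairs $(v,c)$ in which $c$ colors $\delta(v)$. Two nodes are adjacent if they give different colors to some edge of $G$. The maximum stable sets of $H$ have $|V|$ nodes and correspond to the colorings of $E$. The graph $H$ has bounded degree and $N=|V|(m\ell)^k=\Theta(n)$ nodes.

### 2.2 Choice of $G$

Fix a constant $k\ge10^5$ for which [15] gives an explicit family of Ramanujan graphs, and let $G$ be a large member. Write $E(U)$ for the edges inside $U\subseteq V$. The expander mixing lemma gives

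$$2|E(U)|\le \frac{k}{50}|U|\qquad\text{whenever }|U|\le \frac{|V|}{100}.\tag{1}$$

Set $d=\lfloor n/10^5\rfloor$. The following constraints are used only in the analysis, so they need not be explicit.

**Claim 2.1.** *There are sets $P_v\subseteq\{0,1\}^{\delta(v)}$, $v\in V$, such that*

- (a) *no $\zeta\in\{0,1\}^E$ has $\zeta|_{\delta(v)}\in P_v$ for all $v$;*
- (b) *each $P_v$ contains a Hamming ball of radius $\lfloor k/10\rfloor$;*
- (c) *each $P_v$ supports a distribution that is uniform on every set of at most $k/10$ coordinates.*

An assignment *satisfies* $v$ if its restriction to $\delta(v)$ lies in $P_v$.

**Claim 2.2.** *For every $I\subseteq E$ with $|I|\le d$ there is a set $U(I)\subseteq V$ of at most $50|I|/k$ vertices such that each vertex outside $U(I)$ is incident to at most $k/20$ edges of $\bar I:=I\cup\bigcup_{v\in U(I)}\delta(v)$.*

Call an assignment in $\{0,1\}^I$ *extendable* if some extension of it to $\bar I$ satisfies all vertices of $U(I)$. The empty assignment is extendable.

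### 2.3 Gadget and particular inputs

Let $\Sigma=\{0,1\}^\ell$ and $X=(\Sigma^m)^E$. Thus $x\in X$ stores one bit for each edge and each color. We write a coloring of $E$ as $(y,p)\in[m]^E\times[\ell]^E$. The outer pointers $y$ select $x_y\in\Sigma^E$. For $z\in\Sigma^J$ with $J\subseteq E$, the inner pointers select $z_p=(z_{e,p_e})_{e\in J}\in\{0,1\}^J$.

Let $S_{y,p}$ be the maximum stable set belonging to $(y,p)$. Let $S^x$ consist of the nodes $(v,c)$ such that the bits of $x$ selected by $c$ satisfy $v$. Then

$$\mathrm{STAB}_H(S_{y,p})=1\qquad\text{and}\qquad\mathrm{STAB}_H(S^x)=0.$$

Indeed, if $S^x$ contained some $S_{y,p}$, then $(x_y)_p$ would satisfy every vertex.

## 3 Proof strategy

### 3.1 A single gate

Fix $I\subseteq E$ with $|I|\le d$ and an assignment $\rho^*\in\{0,1\}^{\bar I}$ that satisfies $U(I)$. Let $E'=E\setminus\bar I$. For $J\subseteq E$ with $|J|\le d$, define $g_J:\{0,1\}^{E'}\to\{0,1\}$ by setting $g_J(\zeta)=1$ exactly if the restriction of $(\rho^*,\zeta)$ to $J$ is not extendable.

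**Proposition 3.1.** *There is a constant $\ell$ such that, for large $n$ and all such $I,\rho^*$, no gate of size at most $2^n$ admits the following data:*

- *a set $B\subseteq[\ell]^{E'}$ of density at least $2^{-2n-1}$, and an accepted set of wires $T_p$ for each $p\in B$;*
- *a rejected set of wires $T^z$ for each $z\in\Sigma^{E'}$;*
- *for each wire $u$, a partition of $\{z:u\notin T^z\}$ into possibly empty sets $L_{u,J}$, $|J|\le d$, such that*

$$u\in T_p\ \text{ and }\ z\in L_{u,J}\quad\Longrightarrow\quad g_J(z_p)=1.\tag{2}$$

We show that a small circuit always contains a gate with such data. Fix $\ell$ as in the proposition and put $q=|\Sigma|$. Take $m$ and $\alpha$ from Theorem 1.2 with $\gamma=10^{-5}$ and $C=4q$.

### 3.2 Deleting exceptional inputs

Suppose that a circuit of size at most $2^n$ computes $\mathrm{STAB}_H$. Number its nodes $1,\dots,s$ in topological order, with $s$ the output. Let $A_i$ be the set of $x$ such that node $i$ rejects $S^x$.

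Put $X_1=X$. For $i=1,\dots,s$, apply Theorem 1.2 to $A_i\cap X_i$, obtain $R_i$, and put $X_{i+1}=X_i\setminus R_i$. None of these sets depends on $y$. Since $sC^{-n}<1$, one $y$ works in all $s$ applications. Fix it, and let $Z_1,\dots,Z_s$ be the corresponding sets. Their union has density less than $\alpha$.

Call a pair $(I,\rho)$ with $|I|\le d$ and $\rho\in\Sigma^I$ *heavy for $i$* if $\{x\in A_i\cap X_i:x_y=z\}$ has density at least $\alpha$ for every $z\in\Sigma^E$ extending $\rho$. By Theorem 1.2, each $x\in(A_i\cap X_{i+1})\setminus Z_i$ has a set $I_i(x)$ such that

$$\bigl(I_i(x),\,x_y|_{I_i(x)}\bigr)\text{ is heavy for }i.\tag{3}$$

Next we delete inner pointers. Put $Y_1=[\ell]^E$, and let $B_i$ be the set of $p\in Y_i$ such that node $i$ accepts $S_{y,p}$. Obtain $Y_{i+1}$ from $Y_i$ by deleting each $p\in B_i$ for which some $I\subseteq E$ has

$$|\{p'\in B_i:p'|_I=p|_I\}|<2^{-2n-1}\ell^{\,n-|I|}.$$

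Each pair $(i,I)$ accounts for deletions of density at most $2^{-2n-1}$. Hence $Y_{s+1}\neq\emptyset$.

### 3.3 Main argument

**Lemma 3.2.** *If $p\in B_i\cap Y_{i+1}$ and $(I,\rho)$ is heavy for $i$, then $\rho_p$ is not extendable.*

*Proof.* We use induction on $i$. Suppose that $\rho_p$ extends to $\rho^*\in\{0,1\}^{\bar I}$ satisfying $U(I)$.

First let $i$ be the input node $(v,c)$. Since $p\in B_i$, the coloring $(y,p)$ equals $c$ on $\delta(v)$. By heaviness, $z_p$ violates $v$ for every $z$ extending $\rho$. However, $\rho^*$ extends to an assignment satisfying $v$. This is clear if $v\in U(I)$, and otherwise it follows from Claims 2.2 and 2.1(c). That assignment equals $z_p$ for some $z$ extending $\rho$, a contradiction.

Now let $i$ be a gate, and put $E'=E\setminus\bar I$. Extend each $z\in\Sigma^{E'}$ to $\hat z\in\Sigma^E$ by using $\rho$ on $I$ and the constant string $(\rho_e^*,\dots,\rho_e^*)$ on each $e\in\bar I\setminus I$. By heaviness, we can choose

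$$x(z)\in(A_i\cap X_i)\setminus(Z_1\cup\dots\cup Z_s)\qquad\text{with}\qquad x(z)_y=\hat z.$$

Let $T^z$ be the set of wires of gate $i$ carrying $1$ on $S^{x(z)}$. It is rejected.

Since $p$ was not deleted, the projection $B$ of $\{p'\in B_i:p'|_I=p|_I\}$ to $E'$ has density at least $2^{-2n-1}$. Identify each element of $B$ with one preimage $p'$. Let $T_{p'}$ be the set of wires carrying $1$ on $S_{y,p'}$. It is accepted, and we have $\hat z_{p'}=(\rho^*,z_{p'})$.

Consider a wire $u$ attached to node $j<i$. If $u\notin T^z$, then $x(z)\in(A_j\cap X_{j+1})\setminus Z_j$, and we put $z$ into $L_{u,J}$ for $J=I_j(x(z))$. If also $u\in T_{p'}$, then $p'\in B_j\cap Y_{j+1}$. By (3) and the induction hypothesis, $\hat z_{p'}|_J$ is not extendable. This is (2), contradicting Proposition 3.1. ∎

*Proof of Theorem 1.1.* At the output we have $A_s=X$ and $B_s=Y_s$. The density of $X\setminus X_s$ is at most $2^nC^{-n}\le q^{-n}/2$. So each set $\{x\in X_s:x_y=z\}$ has density at least $q^{-n}/2\ge\alpha$, and the empty pair is heavy for $s$.

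For any $p\in Y_{s+1}$, Lemma 3.2 now says that the empty assignment is not extendable, which is false. Every circuit therefore has size greater than $2^n=2^{\Omega(N)}$. ∎

## 4 Preliminaries

### 4.1 Splitting rules

Let $\Omega=\Gamma^m$ for a finite alphabet $\Gamma$ and an arbitrary $m$. A *splitting rule* has a finite set of labels $\tau$ with costs $c(\tau)\ge0$. For each $f:\Omega\to\mathbb R_{\ge0}$ and $j\in[m]$, it gives a decomposition $f=\sum_\tau f^{j,\tau}$ into nonnegative functions.

The rule has *quality* $L$ if, for each $j$, at most $L$ labels ever receive a nonzero function, and if every $f$ satisfies

$$\mathbb E_j\sum_\tau m^{c(\tau)}\bigl(\mathbb E f^{j,\tau}\bigr)^2\le L\,\mathbb Ef^2.\tag{4}$$

A *pattern* is a sequence $\sigma$ of $n$ labels, and its cost $c(\sigma)$ is the sum of their costs. An *$i$-th section* of $a:\Omega^n\to\mathbb R_{\ge0}$ is a function $\xi\mapsto\mathbb E[a(x)\mid x_1,\dots,x_{i-1},\,x_i=\xi]$ with $x_1,\dots,x_{i-1}$ fixed.

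**Lemma 4.1.** *Fix a rule of quality $L$ and a number $d$. For every $a:\Omega^n\to[0,1]$ there are decompositions $a=\sum_\sigma a^{y,\sigma}$, $y\in[m]^n$, into nonnegative functions such that*

- (a) *each nonzero $i$-th section of $a^{y,\sigma}$ is a positive multiple of $f^{y_i,\sigma_i}$ for some $f$;*
- (b) *the tail $t_a(y)=\sum_{c(\sigma)>d}\mathbb E a^{y,\sigma}$ satisfies $\mathbb E_y\,t_a(y)^2\le L^{2n}m^{-d}$.*

*Proof.* For all nonnegative $a$, we construct by induction on $n$ decompositions satisfying (a) and

$$\mathbb E_y\sum_\sigma m^{c(\sigma)}\bigl(\mathbb Ea^{y,\sigma}\bigr)^2\le L^n\,\mathbb Ea^2.\tag{5}$$

The case $n=0$ is trivial. Write $x=(x',\xi)$ and $y=(y',j)$. Apply the rule to each function $a(x',\cdot)$, and put $a_\tau(x')=\mathbb E\,a(x',\cdot)^{j,\tau}$. The function $a_\tau$ does not depend on $y'$. Decompose it inductively and set

$$a^{y,(\sigma',\tau)}(x',\xi)=a_\tau^{y',\sigma'}(x')\cdot\frac{a(x',\cdot)^{j,\tau}(\xi)}{a_\tau(x')},$$

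with value $0$ if the denominator vanishes. These functions sum to $a$. Averaging over $\xi$ returns $a_\tau^{y',\sigma'}$, which gives (a). By induction, the left side of (5) is at most $L^{n-1}\,\mathbb E_{x'}\mathbb E_j\sum_\tau m^{c(\tau)}a_\tau(x')^2$. Applying (4) proves (5).

For each $y$, at most $L^n$ of the functions $a^{y,\sigma}$ are nonzero. So (b) follows from (5) and Cauchy–Schwarz. ∎

### 4.2 A functional over every field

Let $I,\rho^*,E'$ and $g_J$ be as in Section 3.1.

**Lemma 4.2.** *For each field $\mathbb F$ with at least three elements, there is a linear functional $\Lambda$ on the functions $\{0,1\}^{E'}\to\mathbb F$ such that $\Lambda(1)=1$, and $\Lambda(fg_J)=0$ whenever $|J|\le d$ and $f$ depends on at most $d$ variables.*

*For $\mathbb F=\mathbb R$, we may also require that $\Lambda(f)\ge0$ for all nonnegative such $f$, and that $|\Lambda(\chi)|\le1$ for the indicator $\chi$ of every subcube.*

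*Proof.* Choose $\beta\in\mathbb F\setminus\{0,1\}$. Let $\mathbb E_\beta$ denote summation with product weights, using $\beta$ for a one and $1-\beta$ for a zero.

A multilinear polynomial of degree at most $k/10$ is determined by its values on the ball in Claim 2.1(b). Hence there is a function $w_v$, supported on $P_v$, with $\mathbb E_\beta[w_vf]=\mathbb E_\beta f$ for every such polynomial $f$. Over $\mathbb R$ we instead take $\beta=1/2$ and let $w_v\ge0$ be the density from Claim 2.1(c). In both cases, $w_v-1$ has mean zero after any at most $k/10$ of its variables are fixed.

Fix the variables in $\bar I$ to $\rho^*$, put $V'=V\setminus U(I)$, and define

$$\Lambda(f)=\sum_{U\subseteq V',\ |U|\le|V|/100}\mathbb E_\beta\Bigl[f\prod_{v\in U}(w_v-1)\Bigr].$$

Let $f$ depend only on $S\subseteq E'$, where $|S|\le2d$. Call $U$ *tied* if each $v\in U$ is incident to more than $k/20$ edges of $S\cup E(U)$. If $U$ is not tied, some $v\in U$ is incident to at most $k/10$ edges of $\bar I\cup S\cup E(U)$. Its other edges occur only in the factor $w_v-1$, so the term of $U$ vanishes.

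By (1), a tied set in the sum satisfies $k|U|/20\le2|S|+k|U|/50$. Thus $|U|\le67|S|/k\le|V|/1000$. A union of two tied sets is tied, so there is a largest tied set $U^*$ in the sum. For every $U'$ with $U^*\subseteq U'\subseteq V'$ and $|U'|\le|V|/100$, expanding the product gives

$$\Lambda(f)=\mathbb E_\beta\Bigl[f\prod_{v\in U'}w_v\Bigr].\tag{6}$$

Taking $S=\emptyset$ shows $\Lambda(1)=1$. Now apply (6) to $fg_J$ with $U'=U^*\cup(U(J)\cap V')$. Wherever the product is nonzero, every vertex of $U(J)$ is satisfied, because those outside $V'$ are satisfied by $\rho^*$. So $g_J=0$ there, and $\Lambda(fg_J)=0$.

Over $\mathbb R$, equation (6) shows that $\Lambda$ is nonnegative on nonnegative functions of at most $2d$ variables. Its value on each Fourier character of degree at most $2d$ therefore lies in $[-1,1]$. Redefine it to be zero on the other characters, which preserves the properties already proved. The last assertion follows because a subcube indicator has Fourier $\ell_1$-norm $1$. ∎

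## 5 Proof of Theorem 1.2

In this section, $q=|\Sigma|$, $d=\lfloor\gamma n\rfloor$ and $\Omega=\Sigma^m$. We will record for each pointer only a window that contains it. This leaves few enough patterns that we can delete an exceptional set for each of them.

### 5.1 Windows

Put $u=\lceil8q^2\ln m\rceil$. We use a standard separating family (cf. [13]).

**Claim 5.1.** *There is a family $\mathcal W$ of at most $\lceil e(u+1)^2\ln m\rceil$ subsets of $[m]$ with the following property. For each $j\in[m]$ and each set $U\subseteq[m]\setminus\{j\}$ of size at most $u$, some $W\in\mathcal W$ contains $j$ and avoids $U$.*

Call position $j$ *weak* for $f:\Omega\to\mathbb R_{\ge0}$ if $\mathbb E[f\,\mathbf 1_{\xi_j=b}]<\mathbb Ef/(2q)$ for some $b\in\Sigma$. Let $\omega(f)$ be the number of weak positions.

**Claim 5.2.** *We have $e^{\omega(f)/(2q^2)}(\mathbb Ef)^2\le\mathbb Ef^2$.*

We define a splitting rule with labels $(W,b)$, where $W\subseteq[m]$ and $b\in\Sigma\cup\{*\}$. If $j$ is not weak for $f$, keep $f$ as one piece with symbol $*$. Otherwise split it into the pieces $f\,\mathbf 1_{\xi_j=b}$, with symbols $b\in\Sigma$.

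For each nonzero piece, let $U$ be the set of its weak positions other than $j$.

- If $|U|\le u$, give it a *wide* label whose window $W\in\mathcal W$ contains $j$ and avoids $U$. The cost is $0$ for the symbol $*$ and $1$ for any other symbol.
- If $|U|>u$, give it a *narrow* label with window $\{j\}$. The cost is $4$.

Wide and narrow labels are regarded as distinct. By construction, a piece $h$ with label $(W,b)$ satisfies

$$\mathbb E[h\,\mathbf 1_{\xi_{j'}=b'}]\ge\frac{\mathbb Eh}{2q}\qquad\text{for all }j'\in W\text{ and all }b'\text{ allowed by }b.\tag{7}$$

Here $*$ allows every symbol, and $b\in\Sigma$ allows only itself.

The rule has quality $L=3q^2(|\mathcal W|+1)=O(\log^3m)$. The bound on the number of labels is immediate. For each $j$, the piece with symbol $*$, or else all narrow pieces together, contribute at most $\mathbb Ef^2$ to the sum in (4). For narrow pieces this follows from Claim 5.2, since $e^{u/(2q^2)}\ge m^4$ and the pieces have disjoint supports.

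The remaining pieces occur only for weak $j$ and then contribute at most $m(\mathbb Ef)^2$. Their average contribution is at most $\omega(f)(\mathbb Ef)^2\le2q^2\,\mathbb Ef^2$, again by Claim 5.2. This proves (4).

### 5.2 Choice of $R$

Call a pattern *cheap* if its cost is at most $d$. A cheap pattern has at most $d/4$ narrow labels, so there are at most $L^nm^{d/4}$ cheap patterns. Put

$$\eta=(CL)^{-n}m^{-d/4},\qquad\alpha=(2q)^{-n}\eta.$$

Call a nonnegative function on $\Omega^n$ *$\sigma$-balanced* if, for each $i$, all its $i$-th sections satisfy (7) for the label $\sigma_i$. These functions form a closed convex cone.

For each cheap $\sigma$, choose a $\sigma$-balanced function $\psi_\sigma\le\mathbf 1_A$ of maximum mean. Let $R$ be the union of the sets $\{x:\psi_\sigma(x)=1\}$ over all cheap $\sigma$ with $\mathbb E\psi_\sigma<\eta$. The density of $R$ is at most $L^nm^{d/4}\eta=C^{-n}$. For cheap $\sigma$, we have:

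$$\text{if }A\setminus R\text{ supports a nonzero }\sigma\text{-balanced function, then }\mathbb E\psi_\sigma\ge\eta.\tag{8}$$

Otherwise $\psi_\sigma<1$ on $A\setminus R$, and adding a small multiple of that function would increase the mean of $\psi_\sigma$.

### 5.3 Choice of $Z$

Apply Lemma 4.1 to $a=\mathbf 1_{A\setminus R}$. By Markov's inequality,

$$\Pr_y\bigl[t_a(y)>C^{-n}\alpha\bigr]\le(2qC^2L^2)^{2n}m^{-d/2}.$$

Since $L=O(\log^3m)$ and $d\ge\gamma n/2$ for large $n$, this is at most $C^{-n}$ if $m$ is a sufficiently large constant.

Fix $y$ with $t_a(y)\le C^{-n}\alpha$. Let $Z$ consist of those $x\in A\setminus R$ at which $a^{y,\sigma}$ vanishes for all cheap $\sigma$. Its density is at most $t_a(y)$.

For $x\in A\setminus(R\cup Z)$, choose a cheap $\sigma=((W_i,b_i))_{i\le n}$ with $a^{y,\sigma}(x)>0$. Put $I=\{i:b_i\ne*\}$, so that $|I|\le d$. By Lemma 4.1(a), the function $a^{y,\sigma}$ is $\sigma$-balanced, $y_i\in W_i$ for all $i$, and $x_{i,y_i}=b_i$ for $i\in I$. Hence (8) gives $\mathbb E\psi_\sigma\ge\eta$.

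Let $z$ agree with $x_y$ on $I$, and sample $x'$ with probability proportional to $\psi_\sigma$. Given any values of its first $i-1$ blocks, (7) shows that $x'_{i,y_i}=z_i$ with probability at least $1/(2q)$. Since $\psi_\sigma\le\mathbf 1_A$, the set $\{x'\in A:x'_y=z\}$ has density at least $(2q)^{-n}\eta=\alpha$. ∎

## 6 Proof of Proposition 3.1

Suppose that such data exist, and put $n'=|E'|\ge n-51d$. For each gate type we derive $\ell^{d}\le2^{O(n)}$, with an absolute implied constant. Since $d=\Omega(n)$, this fails for a large constant $\ell$.

### 6.1 Span program gates

We may extend the field so that it has at least three elements. For $p\in B$, write the target as a combination of the vectors of $T_p$, with coefficients $\lambda_u(p)$. For each $z$, choose a linear functional that is $1$ on the target and $0$ on the vectors of $T^z$. Let $a_u(z)$ be its value on the vector of $u$.

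Then $\sum_u\lambda_u(p)a_u(z)=1$, and each nonzero term has $u\in T_p\setminus T^z$. By (2),

$$1=\sum_{u,J}\lambda_u(p)\,a_u(z)\,\mathbf 1_{L_{u,J}}(z)\,g_J(z_p).\tag{9}$$

Take $\Lambda$ from Lemma 4.2, and put $Q(\zeta)=(-1)^{n'-|\zeta|}\Lambda(\mathbf 1_{\{\zeta\}})$. For any function $g$, Möbius inversion shows that the coefficient of $\prod_{e\in M}\zeta_e$ in the multilinear polynomial representing $Qg$ is

$$(-1)^{n'-|M|}\Lambda\Bigl(g\prod_{e\in E'\setminus M}(1-\zeta_e)\Bigr).$$

So $Q$ has top coefficient $1$, while each $Qg_J$ has degree less than $n'-d$.

The functions $z\mapsto Q(z_p)$, $p\in B$, are linearly independent, since their top monomials $\prod_ez_{e,p_e}$ are distinct. Multiplying (9) by $Q(z_p)$ shows that they all lie in the span of certain products. Each product consists of one of at most $4^n$ functions $a_u\mathbf 1_{L_{u,J}}$ and a monomial of degree less than $n'-d$ with at most one variable per edge. There are at most $2^n\ell^{n'-d}$ such monomials. Therefore

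$$2^{-2n-1}\ell^{n'}\le|B|\le8^n\ell^{n'-d},$$

which gives $\ell^d\le2\cdot32^n$.

### 6.2 Nonnegative certificates

The other two gate types are handled by the following lemma, which tolerates a small error. Say that $p$ *refutes* a function $a$ on $\Sigma^{E'}$ if, for some $J$, we have $g_J(z_p)=1$ on the support of $a$. By (2), $p$ refutes every function supported in $L_{u,J}$ when $u\in T_p$.

**Lemma 6.1.** *Let $a_1,\dots,a_r:\Sigma^{E'}\to[0,1]$, and let $B'\subseteq[\ell]^{E'}$ have density at least $2^{-2n-2}$. Suppose that each $p\in B'$ has coefficients $\lambda_h(p)\in[-r,r]$ such that $p$ refutes $a_h$ whenever $\lambda_h(p)<0$, and*

$$\mathbb E_z\Bigl|1+\sum_h\lambda_h(p)a_h(z)\Bigr|\le2^{-n-1}.\tag{10}$$

*Then $\ell^{d/2}\le8\cdot24^nr^2$.*

*Proof.* We define a splitting rule on $\{0,1\}^\ell$ with labels $*,0,1$ and costs $0,1,1$. Given $f$ and $j$, let $\nu_b=\mathbb E[f\,\mathbf 1_{\xi_j=b}]$ and put

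$$f^{j,*}(\xi)=f(\xi)\frac{\min(\nu_0,\nu_1)}{\nu_{\xi_j}},\qquad f^{j,b}=(f-f^{j,*})\mathbf 1_{\xi_j=b},$$

where $0/0=0$. The bit $\xi_j$ is unbiased under $f^{j,*}$. One of the other two pieces is zero, and the remaining one has mean $|\nu_0-\nu_1|=|\hat f(\{j\})|$. By Parseval's identity, the rule has quality $3$.

Apply Lemma 4.1 to $a:\Sigma^{E'}\to[0,1]$. A pattern $\sigma$ describes a subcube of $\{0,1\}^{E'}$ of codimension $c(\sigma)$. Let $\chi_\sigma$ be its indicator. By Lemma 4.1(a), $z_p$ is uniform on this subcube under $a^{p,\sigma}$. Thus

$$\mathbb E[a(z)\mid z_p=\zeta]=\sum_\sigma2^{c(\sigma)}\bigl(\mathbb Ea^{p,\sigma}\bigr)\chi_\sigma(\zeta).$$

Let $\Lambda_p(a)$ be the value of the real functional from Lemma 4.2 on the left side. The map $\Lambda_p$ extends linearly to all real functions, with $\Lambda_p(1)=1$ and $|\Lambda_p(a)|\le2^n\mathbb E|a|$.

Terms of cost at most $d$ contribute nonnegatively. If $p$ refutes $a$, each such nonzero term has $\chi_\sigma=\chi_\sigma g_J$ and so contributes zero. The other terms contribute at most $2^nt_a(p)$ in absolute value. Applying $\Lambda_p$ to the function in (10) therefore gives

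$$\frac12\ge1-2^nr\sum_ht_{a_h}(p)\qquad\text{for all }p\in B'.$$

By Lemma 4.1(b), $\mathbb E_p\,t_{a_h}(p)\le3^n\ell^{-d/2}$. Averaging over all $p$ yields $2^{-3n-3}\le r^23^n\ell^{-d/2}$. ∎

It remains to find such certificates with $r=2^{O(n)}$. We may add zero functions to make $r$ exceed the coefficients.

### 6.3 MIP gates

We use the following form of the main theorem of [8]. Suppose a polytope $P$ has a mixed-integer formulation with $\mu$ inequalities and $\kappa$ integer variables, and let $\varepsilon\in(0,1]$. Then some polyhedron with at most $\mu(1+\kappa/\varepsilon)^{O(\kappa)}$ facets projects affinely onto a set $P'\supseteq P$ such that every linear function $c$ satisfies

$$\sup_{P'}c\le\max_Pc+\varepsilon\bigl(\max_Pc-\min_Pc\bigr).$$

Take $P=\operatorname{conv}\{\chi(F):F\in\mathcal F\}$ and $\varepsilon=1/(2|\mathcal V|)$. By our definition of gate size, the polyhedron has $2^{O(n)}$ facets. For every rejected $T$, the inequality $\chi(T)^\top w\le\theta-\frac12$ is valid on $P'$. By Farkas' lemma, as in [22], the matrix $(\theta-\frac12-|F\cap T|)_{F,T}$ has nonnegative rank $2^{O(n)}$.

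For $p\in B$, choose $F_p\in\mathcal F$ with $|F_p\cap T_p|\ge\theta$. We have

$$2\,|(F_p\cap T_p)\setminus T^z|=1+K(z,p),$$

where

$$\tfrac12K(z,p)=\bigl(|F_p\cap T_p|-\theta\bigr)+\bigl(\theta-\tfrac12-|F_p\cap T^z|\bigr)+|(F_p\setminus T_p)\cap T^z|.$$

So $K$ has nonnegative rank $2^{O(n)}$ and entries at most $2|\mathcal V|$. Write $K=\sum_h\lambda_h(p)a_h(z)$ with nonnegative factors and $\max_za_h(z)=1$. Then $\lambda_h(p)\le2|\mathcal V|$, and

$$1+\sum_h\lambda_h(p)a_h-2\sum_{u\in F_p\cap T_p}\sum_J\mathbf 1_{L_{u,J}}=0.$$

All functions with negative coefficients are refuted by $p$, so Lemma 6.1 applies with $r=2^{O(n)}$.

### 6.4 Slice gates

Here $|T_p|\ge|T^z|$ and $T_p\ne T^z$. Choose independent uniformly random sets $D_1,\dots,D_{n+2}\subseteq\mathcal V$. Call $(z,p)$ *separated* if $|T_p\cap D_i|$ and $|T^z\cap D_i|$ have different parities for some $i$. This fails with probability $2^{-n-2}$. By averaging, we can fix the sets so that, for at least half of the $p\in B$, at most a $2^{-n-1}$ fraction of the $z$ are not separated. These $p$ form $B'$.

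For each $i$, partition the set of all $z$ into classes according to the parities of $|T^z\cap D_1|,\dots,|T^z\cap D_i|$ and the two numbers $|T^z\cap D_i|$ and $|T^z|$. This gives $2^{O(n)}$ classes in total. For fixed $p$, the classes whose parities first differ from those of $T_p$ at their last index partition the separated $z$.

Let $\Pi$ be such a class, with index $i$. Since $|T_p|\ge|T^z|$, one of the sets $D\in\{D_i,\mathcal V\setminus D_i\}$ has

$$\Delta:=|T_p\cap D|-|T^z\cap D|\ge1.$$

Both $D$ and $\Delta$ depend only on $\Pi$ and $p$. Hence

$$-\mathbf 1_\Pi=\frac1\Delta\sum_{u\in D\setminus T_p}\mathbf 1_{\{z\in\Pi:\,u\in T^z\}}-\frac1\Delta\sum_{u\in D\cap T_p}\sum_J\mathbf 1_{\Pi\cap L_{u,J}}.$$

Sum this identity over the classes just described and add $1$. The result is the indicator of the non-separated $z$, so (10) holds. The functions on the right come from a fixed list of $2^{O(n)}$ indicators, and those with negative coefficients are refuted by $p$. Lemma 6.1 completes the proof. ∎

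## A Proofs of Claims

**Claim 2.1.** Let $t=\lfloor k/10\rfloor$. A Hamming ball of radius $t$ in $\mathbb F_2^k$ has at most $2^{0.47k}$ points. A maximal linear code of distance greater than $t$ has covering radius at most $t$, so its dual also has at most $2^{0.47k}$ points. The uniform distribution on the dual is uniform on any $t$ coordinates.

Let $P$ be the union of the dual and one ball, so that $|P|<2^{k/2}$. Let the $P_v$ be independent uniformly random translates of $P$. Then (b) and (c) hold. The expected number of assignments satisfying all vertices is less than $2^n2^{-k|V|/2}=1$, so some choice satisfies (a). ∎

**Claim 2.2.** Start with $U=\emptyset$. Add a vertex to $U$ whenever more than $k/20$ of its edges lie in $I$ or are incident to the current set $U$. As long as $|U|\le|V|/100$, inequality (1) gives

$$\frac k{20}|U|\le2|I|+|E(U)|\le2|I|+\frac k{100}|U|.$$

Hence $|U|\le50|I|/k\le|V|/4000$. Vertices are added one at a time, so for large $G$ the process stops within this bound. ∎

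**Claim 5.1.** Include each position in a random set independently with probability $1/(u+1)$. This set serves a given pair $(j,U)$ with probability greater than $1/(e(u+1))$. There are at most $m^{u+1}$ pairs, so a union bound shows that $\lceil e(u+1)^2\ln m\rceil$ independent sets serve all of them with positive probability. ∎

**Claim 5.2.** We may assume $\mathbb Ef=1$. By Jensen's inequality, $\ln\mathbb Ef^2\ge\mathbb E[f\ln f]$. The right side is the relative entropy of $f$ with respect to the uniform product measure, and it is at least the sum of the relative entropies of the $m$ marginals. A weak marginal has statistical distance greater than $1/(2q)$ from uniform. By Pinsker's inequality, it contributes at least $1/(2q^2)$. ∎
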